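\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{S}}
\newcommand{\PSL}{\mathrm{PSL}_2(\R)}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\spinc}{Spin\textsuperscript{c} }

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Heegaard Floer homology and actions on the circle]{Heegaard Floer homology and actions of fibered 3-manifold groups on the circle}
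\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a closed oriented 3-manifold which fibers over the circle with fiber of genus at least two. We show that every non-torsion \spinc structure in which Heegaard Floer homology has nonzero Euler characteristic gives a faithful action of $\pi_1(Y)$ on the circle, whose Euler class is determined by the \spinc structure. In the next-to-extremal \spinc structures of a hyperbolic $Y$, it is enough that the homology be nonzero. As a consequence, for a generic monodromy, every Euler number allowed by the Milnor--Wood inequality is realized.
\end{abstract}

\maketitle

\section{Introduction}

The Heegaard Floer homology of a closed oriented 3-manifold $Y$ splits by \spinc structures,
$$HF^+(Y)=\bigoplus_{\fs\in\mathrm{Spin}^c(Y)}HF^+(Y,\fs).$$
Gripp and Huang~\cite{GH} refined this splitting to a grading by homotopy classes of oriented 2-plane fields, and proved that the invariant of a contact structure $\xi$ has degree $[\xi]$. Together with the nonvanishing theorems of Ozsv\'ath--Szab\'o, this says that a fillable contact structure or a taut foliation forces Floer homology, possibly with twisted coefficients, to be nonzero in a specified degree.

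Much less is known in the opposite direction: what structure on $Y$ does a nonzero Floer group force? The L-space conjecture~\cite{BGW,J} predicts that an irreducible rational homology sphere with nonzero reduced Floer homology has a taut foliation, and that its fundamental group acts on the line. This is known for graph manifolds~\cite{BC,HRRW} and in many other families. The usual proofs compute the Floer homology and construct the foliation or the action separately. When $b_1(Y)>0$, the known foliations account for extremal \spinc structures, those which detect the Thurston norm. In this paper we treat the remaining \spinc structures of a fibered manifold, and we use their Floer homology to produce group actions.

We first set up the notation. Suppose that $Y$ fibers over $S^1$, with connected fiber $\Sigma$ of genus $g\ge2$ and monodromy $\varphi$. We write $G=\pi_1(Y)$ and $\pi=\pi_1(\Sigma)$. Let $\fs_0$ be the \spinc structure of the plane field tangent to the fibers, and let $\bar\fs_0$ be its conjugate. Every \spinc structure has the form $\fs_\Gamma=\fs_0+\PD(\Gamma)$ for a unique $\Gamma\in H_1(Y;\Z)$. The \emph{degree} of $\Gamma$ is $d=\Gamma\cdot\Sigma$, so $\langle c_1(\fs_\Gamma),\Sigma\rangle=2d+2-2g$. We put
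$$e_\Gamma=\fs_\Gamma-\bar\fs_0=c_1(\fs_0)+\PD(\Gamma)\in H^2(Y;\Z).$$
We denote by $\tau(\Gamma)\in\Z$ the coefficient of $\Gamma$ in the Turaev torsion of $Y$, expanded in nonnegative degrees and normalized by $\tau(0)=1$; see (\ref{zeta}).

An orientation-preserving action of $G$ on $S^1$ has an Euler class in $H^2(Y;\Z)$. Its value on $\Sigma$ is the \emph{Euler number}, which has absolute value at most $2g-2$ by the Milnor--Wood inequality~\cite{M,W}. We say that a class is \emph{realized} if it is the Euler class of a faithful action. The set of realized classes is symmetric under $e\mapsto -e$. It contains $0$, because $G$ is left-orderable, and it contains $c_1(\fs_0)$, because of Nielsen's action of $G$ on the circle at infinity of $\Sigma$.

Our main result is the following.

\begin{thm}\label{main}
Let $\Gamma\in H_1(Y;\Z)$ have degree $d$. The class $e_\Gamma$ is the Euler class of a faithful action of $\pi_1(Y)$ on the circle in each of the following cases.
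\begin{enumerate}
\item[(a)] $0\le d<2g-2$ and $\tau(\Gamma)\ne0$.
\item[(b)] $\fs_\Gamma$ is not torsion and $\chi(HF^+(Y,\fs_\Gamma))\neq0$. If $b_1(Y)=1$, we also require $d<g-1$.
\item[(c)] $Y$ is hyperbolic, $g\ge3$, $d=1$ and $HF^+(Y,\fs_\Gamma)\ne0$.
\end{enumerate}
\end{thm}

\begin{rmk}
The extra requirement in (b) can always be met by conjugating the \spinc structure. When $b_1(Y)\geq2$, we may apply (b) to both $\fs$ and $\bar\fs$. So if $\fs$ is not torsion and $\chi(HF^+(Y,\fs))\ne0$, then both $\fs-\fs_0$ and $\fs-\bar\fs_0$ are realized.
\end{rmk}

\begin{rmk}
The universal circles of co-oriented taut foliations~\cite{CD} and the ideal circles of pseudo-Anosov flows have the Euler classes of plane fields, which are even. An action lifted from a proper quotient of the circle has Euler number at most $g-1$ in absolute value. So when $d$ is odd and $d<g-1$, the actions of Theorem~\ref{main} come from none of these constructions.
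\end{rmk}

Thurston asked which integral classes in the unit ball of the dual Thurston norm are Euler classes of geometric structures; see Yazdi's survey~\cite{Y} for the versions concerning foliations, contact structures and actions on the circle. If $b_1(Y)=1$, then modulo torsion the problem is to decide which integers in $[2-2g,2g-2]$ are Euler numbers. Theorem~\ref{main} has the following consequences. Let $\varphi_*$ act on $H_1(\Sigma)$, and write
$$\frac{\det(1-u\varphi_*)}{(1-u)^2}=\sum_{d\ge0}c_d\,u^d.$$

\begin{cor}\label{half}
If $0\le d<2g-2$ and $c_d\ne0$, then $G$ has a faithful action on the circle with Euler number $2g-2-d$. If $b_1(Y)=1$, then for every $0\le k\le 2g-2$, at least one of $k$ and $2g-2-k$ is the Euler number of a faithful action.
\end{cor}

\begin{cor}\label{all}
The Euler numbers of faithful actions of $G$ on the circle are exactly the integers $k$ with $|k|\le 2g-2$ in the following cases.
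\begin{enumerate}
\item[(a)] $Y$ is the $0$-surgery on an L-space knot of genus $g\ge 2$ in $S^3$.
\item[(b)] $\varphi$ is given by a simple random walk of length $n$ on the mapping class group, with probability tending to $1$ as $n\to\infty$.
\end{enumerate}
\end{cor}

Some hypothesis is needed here: Proposition~\ref{example} gives fibered manifolds with no action of Euler number $2g-3$.

\begin{rmk}
Our results do not prove a case of the L-space conjecture, since we use the fibration throughout. For $d\ge2$ we also do not know whether $HF^+(Y,\fs_\Gamma)\ne0$ suffices when the Euler characteristic vanishes.
\end{rmk}

The proof combines two known theorems. Hitchin~\cite{H} showed that the space of representations $\pi\to\PSL$ of Euler number $d+2-2g$ has the homotopy type of $\Sym^d(\Sigma)$. So the Lefschetz numbers of $\varphi$ on this space are coefficients of the torsion. The space is not compact, and a nonzero Lefschetz number need not give a representation of $G$. But Brumfiel~\cite{B2} showed that it does give a fixed point in the real spectrum, and he applied this to Teichm\"uller space; see also Burger--Iozzi--Parreau--Pozzetti~\cite{BIPP}. We turn such a fixed point into an action of $G$, and we use finite covers of the representation space to control its integral Euler class.

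Culler--Dunfield~\cite{CuD} and Dunfield--Rasmussen~\cite{DR} related the Alexander polynomial to representations of knot groups in $\PSL$. Boyer--Gordon--Hu~\cite{BGH} obtained new actions on the circle from the singular orbits of pseudo-Anosov flows. Our actions need not be projective, and they need not be associated with singular orbits.

Here is an outline of the paper. Section~\ref{SecFix} proves the form of Brumfiel's theorem that we need. In Section~\ref{SecRep} we introduce the representation spaces and compute their Lefschetz numbers. In Section~\ref{SecAct} we construct the actions and prove Theorem~\ref{main}. Section~\ref{SecCor} contains the proofs of the corollaries and the example.

\section{Fixed points at infinity}\label{SecFix}

We use the following standard facts about semi-algebraic sets~\cite{BCR}. Every semi-algebraic set is semi-algebraically homeomorphic to a union of open simplices of a finite simplicial complex. Such a triangulation can be chosen so that finitely many given semi-algebraic subsets are unions of open simplices. Every semi-algebraic surjection has a semi-algebraic section, which need not be continuous.

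By an \emph{ultrafilter} on a semi-algebraic set $X$, we mean an ultrafilter in the Boolean algebra of its semi-algebraic subsets. These form a compact Hausdorff space. If $f:X\to X$ is continuous, we write $L(f)$ for its Lefschetz number on rational homology. The next result is a version of Brumfiel's theorem~\cite{B2}. We include a proof.

\begin{thm}\label{fix}
Let $f:X\to X$ be a semi-algebraic homeomorphism with $L(f)\ne0$. Then $f$ fixes an ultrafilter on $X$.
\end{thm}

\begin{proof}
\textit{Step 1}: We show that for every finite partition of $X$ into semi-algebraic sets, there is a point $x$ such that $x$ and $f(x)$ lie in the same piece.

Choose a triangulation which refines the partition. Let $P$ be the set of its open simplices in $X$, ordered by the face relation. Choose a second triangulation, with poset $P'$, in which $s$ and $f^{-1}(s)$ are unions of open simplices for all $s\in P$. Define $a,b:P'\to P$ by
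$$s'\subset a(s'),\qquad f(s')\subset b(s').$$
Both maps preserve the order, by continuity.

We give a finite poset the topology whose open sets are the upward closed sets. If $U$ is a union of open simplices, then the projection from $U$ to the poset of these simplices is continuous. The preimage of the smallest neighborhood of a simplex is its open star in $U$, which is contractible. By McCord's theorem~\cite{Mc}, this projection identifies the homology of $U$ with that of the order complex of the poset, naturally for order-preserving maps. It follows that $a_*$ is an isomorphism and that $b_*a_*^{-1}$ corresponds to $f_*$.

Let $c=(s_0<\dots<s_k)$ be a chain in $P$. The set $U_c=s_0\cup\dots\cup s_k$ is acyclic, because the order complex of $c$ is a simplex. It is also the union of the simplices in $a^{-1}(c)$. So the order complex of $a^{-1}(c)$ is acyclic. The acyclic carrier theorem gives a chain map $\lambda$, from the simplicial chains of the order complex of $P$ to those of $P'$, such that $\lambda(c)$ is supported in $a^{-1}(c)$. By the same theorem, $a_\#\lambda$ is chain homotopic to the identity. Hence $b_\#\lambda$ has Lefschetz number $L(f)\ne0$.

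By the Hopf trace formula, some chain $c$ appears in $b_\#\lambda(c)$. So there is a chain $s_0'<\dots<s_k'$ in $a^{-1}(c)$ with $b(s_i')=s_i$ for all $i$. Write $a(s_i')=s_{j(i)}$. The map $j$ is a nondecreasing self-map of $\{0,\dots,k\}$, so $j(i)=i$ for some $i$. For every $x\in s_i'$, both $x$ and $f(x)$ lie in $s_i$.

\smallskip
\textit{Step 2}: For each finite partition, consider the ultrafilters $\fu$ such that $\fu$ and $f(\fu)$ contain the same piece. They form a closed set, which by Step~1 contains a principal ultrafilter. This set decreases when the partition is refined. By compactness, some $\fu$ belongs to all of these sets, and then $f(\fu)=\fu$.
\end{proof}

\section{The representation spaces}\label{SecRep}

Throughout this section we fix $d$ with $0\le d<2g-2$.

\subsection{The Euler class of a section}

Let $X$ be the space of conjugacy classes of representations $\rho:\pi\to\PSL$ of Euler number $d+2-2g$. This number is negative. In particular, the image of $\rho$ is not amenable, so it is non-elementary and has trivial centralizer.

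Given a complex structure on $\Sigma$, there is a unique $\rho$-equivariant harmonic map $v:\widetilde\Sigma\to\HH^2$ by~\cite{D}. The line bundle $v^*T\HH^2$ descends to a holomorphic line bundle $\mathcal L$ on $\Sigma$, whose unit circle bundle is isomorphic to the flat circle bundle of $\rho$. The derivative $\partial v$ is a holomorphic section of $K_\Sigma\otimes\mathcal L$. It is not identically zero, since
$$\int_\Sigma \big(|\partial v|^2-|\bar\partial v|^2\big)=-2\pi\deg\mathcal L>0.$$
Let $p(\rho)\in\Sym^d(\Sigma)$ be its divisor. It depends continuously on $\rho$ and on the complex structure.

\begin{thm}[Hitchin {\cite[Section 10]{H}}]\label{hitchin}
The map $p:X\to\Sym^d(\Sigma)$ is the projection of a vector bundle. In particular, it is a homotopy equivalence.
\end{thm}

We now perform this construction on every fiber $\Sigma_\theta$ of $Y\to S^1$. Let $\XX\to S^1$ be the bundle whose fiber is the space $X$ associated with $\Sigma_\theta$. For a suitable $t\in G$ which generates $G/\pi$, the monodromy of $\XX$ is
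$$f[\rho]=[\,w\mapsto\rho(t^{-1}wt)\,].$$
Let $\YY\to S^1$ be the bundle with fiber $\Sym^d(\Sigma_\theta)$. A choice of fiberwise complex structure on $Y$ gives a fiberwise homotopy equivalence $p:\XX\to\YY$.

A section of $\YY$ is a closed 1-cycle in $Y$ of degree $d$. For a section $\sigma$ of $\XX$, we denote by $\Gamma(\sigma)\in H_1(Y;\Z)$ the class of $p\circ\sigma$. The section $\sigma$ also gives a flat $\PSL$-bundle on each $\Sigma_\theta$. These bundles have no automorphisms, so they fit together into a $\PSL$-bundle on $Y$. Let $e(\sigma)\in H^2(Y;\Z)$ be the Euler class of the associated circle bundle.

\begin{lemma}\label{euler}
We have $e(\sigma)=e_{\Gamma(\sigma)}$.
\end{lemma}

\begin{proof}
The fiberwise harmonic maps define a complex line bundle $\mathcal L$ on $Y$ with $c_1(\mathcal L)=e(\sigma)$. Let $K$ be the fiberwise cotangent bundle, so that $c_1(K)=-c_1(\fs_0)$. The sections $\partial v$ form a continuous section of $K\otimes\mathcal L$. It is holomorphic on each fiber, and its zero cycle is $p\circ\sigma$. Therefore $e(\sigma)-c_1(\fs_0)=\PD(\Gamma(\sigma))$.
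\end{proof}

\subsection{Fixed points on the symmetric product}

Let $\chi:H_1(Y;\Z)\to\C^*$ be a character, regarded as a local system on $Y$. The monodromy induces automorphisms $\varphi_i^\chi$ of $H_i(\Sigma;\chi)$. The torsion of a mapping torus is its Lefschetz zeta function~\cite{F,HL}, that is,
\begin{equation}\label{zeta}
\sum_\Gamma\tau(\Gamma)\,\chi(\Gamma)\,u^{\Gamma\cdot\Sigma}=\prod_{i=0}^2\det(1-u\varphi_i^\chi)^{(-1)^{i+1}}.
\end{equation}
In each degree, only finitely many $\tau(\Gamma)$ are nonzero.

Homotope the monodromy $\Sym^d(\varphi)$ of $\YY$ to a map $F$ with finitely many fixed points. Each fixed point $y$ determines a homotopy class of sections of $\YY$. By Theorem~\ref{hitchin}, it also determines a homotopy class of sections $\sigma_y$ of $\XX$. We write $\Gamma(y)=\Gamma(\sigma_y)$. The following formula is well known; compare~\cite{S}.

\begin{lemma}\label{index}
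For every $\Gamma$ of degree $d$, we have $\sum_{\Gamma(y)=\Gamma}\ind(y)=\tau(\Gamma)$.
\end{lemma}

\begin{proof}
The $d$-th symmetric power of $\chi$ is a rank one local system on $\YY$, whose holonomy along a section of class $\Gamma$ is $\chi(\Gamma)$. The homology of $\Sym^d(\Sigma)$ with these coefficients is the graded $d$-th symmetric power of $H_*(\Sigma;\chi)$. The alternating trace of the monodromy on it is the coefficient of $u^d$ on the right side of (\ref{zeta}). By the Lefschetz formula with local coefficients, this trace is also $\sum_y\ind(y)\chi(\Gamma(y))$. Since this holds for every $\chi$, the lemma follows.
\end{proof}

\subsection{Finite covers}

Fix a class $e\in H^2(Y;\Z)=H^2(G;\Z)$ with $\langle e,\Sigma\rangle=d+2-2g$, and fix $m\ge1$. Let
$$1\to\Z/m\to\widetilde G\to G\to1$$
be the central extension whose class is $e$ modulo $m$. We write $z$ for the generator of $\Z/m$, $\widetilde\pi$ for the preimage of $\pi$, and $\tilde t$ for a lift of $t$.

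Let $M_m$ be the group of homeomorphisms of $S^1\subset\C$ which cover orientation-preserving M\"obius transformations under $\omega\mapsto\omega^m$. It is the connected $m$-fold cover of $\PSL$. Its center is generated by the rotation $\zeta$ through $2\pi/m$. We define $X_m$ to be the space of conjugacy classes of homomorphisms
$$\tilde\rho:\widetilde\pi\to M_m,\qquad \tilde\rho(z)=\zeta,$$
which cover a point of $X$. Every point of $X$ has such a lift, because of the condition on $\langle e,\Sigma\rangle$. So $X_m\to X$ is a principal $\Hom(\pi,\Z/m)$-bundle. The map $f$ lifts to
$$f_m[\tilde\rho]=[\,w\mapsto\tilde\rho(\tilde t^{-1}w\tilde t)\,],$$
and the mapping torus $\XX_m$ of $f_m$ is a finite cover of $\XX$.

These objects are semi-algebraic. Indeed, an element of $M_m$ is specified by a M\"obius transformation and by the image of $1\in S^1$. The graph of the action of $M_m$ on $S^1$ is a connected component of a semi-algebraic set, so it is semi-algebraic. The homomorphisms $\tilde\rho$ form a union of connected components of a semi-algebraic subset of $M_m^{2g}$.

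To take the quotient, fix generators $w_i$ of $\pi$. Since $\rho$ is non-elementary, the function $q\mapsto\sum_i\cosh \mathrm{dist}(q,\rho(w_i)q)$ has a unique minimum on $\HH^2$. The homomorphisms for which the minimum is at the origin form a semi-algebraic set, and $X_m$ is its quotient by the compact group of rotations. This quotient is semi-algebraic by~\cite{B1}. The maps $\tilde\rho\mapsto[\tilde\rho]$ and $f_m$ have semi-algebraic graphs.

\begin{lemma}\label{lift}
A section $\sigma$ of $\XX$ lifts to a section of $\XX_m$ if and only if $e(\sigma)-e\in mH^2(Y;\Z)$. In that case the number of lifts is the number $N\geq1$ of $\varphi$-invariant elements of $\Hom(\pi,\Z/m)$.
\end{lemma}

\begin{proof}
Pull the circle bundle of $\sigma$ back to the universal cover of $Y$, and take its fiberwise $m$-fold cover. The lifts of the deck transformations form a central extension $\widehat G$ of $G$ by $\Z/m$, whose class is $e(\sigma)$ modulo $m$. Let $\widehat\pi\subset\widehat G$ be the preimage of $\pi$, and let $\hat t$ be a lift of $t$.

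A point of $X_m$ above $\sigma(0)$ is the same as an isomorphism of central extensions $\widetilde\pi\to\widehat\pi$. The lift of $\sigma$ which starts at this point closes up exactly when the isomorphism intertwines conjugation by $\tilde t$ with conjugation by $\hat t$. This is the condition for it to extend to an isomorphism of central extensions $\widetilde G\to\widehat G$. Such an isomorphism exists if and only if $e(\sigma)$ and $e$ agree in $H^2(Y;\Z/m)$, which is equivalent to $e(\sigma)-e\in mH^2(Y;\Z)$. Two closed lifts differ by an invariant element of $\Hom(\pi,\Z/m)$, and every invariant element occurs.
\end{proof}

\begin{prop}\label{lef}
The Lefschetz number of $f_m$ is
$$L(f_m)=N\sum\tau(\Gamma),$$
where the sum is over the classes $\Gamma$ of degree $d$ with $e_\Gamma-e\in mH^2(Y;\Z)$.
\end{prop}

\begin{proof}
We transport the cover $\XX_m\to\XX$ to $\YY$ by the fiberwise homotopy equivalence $p$. Then $L(f_m)$ is the Lefschetz number of the corresponding lift of $F$ to a finite cover of the compact manifold $\Sym^d(\Sigma)$. The fixed points of this lift above $y$ correspond to the closed lifts of $\sigma_y$, and each of them has index $\ind(y)$. Now apply Lemmas~\ref{euler}, \ref{index} and \ref{lift}.
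\end{proof}

\section{The construction of the actions}\label{SecAct}

\subsection{From an ultrafilter to an action}

\begin{prop}\label{action}
Suppose that $f_m$ fixes an ultrafilter $\fu$ on $X_m$. Then $G$ has a faithful action on the circle whose Euler class is congruent to $e$ modulo $mH^2(Y;\Z)$.
\end{prop}

\begin{proof}
Choose a representative $\tilde\rho_x$ of each $x\in X_m$, depending semi-algebraically on $x$. By the definition of $f_m$, we can choose $h_x\in M_m$, also semi-algebraically, so that
\begin{equation}\label{conj}
\tilde\rho_{f_m(x)}(\tilde tw\tilde t^{-1})=h_x\,\tilde\rho_x(w)\,h_x^{-1}\qquad\text{for all } w\in\widetilde\pi.
\end{equation}
Neither choice needs to be continuous.

Let $C$ be the set of semi-algebraic maps $s:X_m\to S^1$, where two maps are identified if they agree on a member of $\fu$. Given three distinct elements of $C$, the set on which their values are positively ordered is semi-algebraic, and so is the set on which they are negatively ordered. Exactly one of these sets belongs to $\fu$. This defines a circular order on $C$.

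For $w\in\widetilde\pi$ and $s\in C$, we set
$$(w\cdot s)(x)=\tilde\rho_x(w)\,s(x),\qquad(\tilde t\cdot s)(f_m(x))=h_x\,s(x).$$
The first formula defines an order-preserving action of $\widetilde\pi$. The second defines an order-preserving bijection of $C$, because $f_m$ is a semi-algebraic bijection which fixes $\fu$. By (\ref{conj}),
$$\tilde t\cdot(w\cdot s)=(\tilde tw\tilde t^{-1})\cdot(\tilde t\cdot s).$$
Since $\widetilde G=\widetilde\pi\rtimes\langle\tilde t\rangle$, we obtain an action of $\widetilde G$ on $C$. The element $z$ acts by the rotation $\zeta$. So $G$ acts on $\overline C=C/\langle\zeta\rangle$, which is the circularly ordered set defined in the same way using maps to $S^1/\langle\zeta\rangle$.

We now compute the Euler class. Fix $s\in C$. Each $a\in G$ has a unique lift $\hat a\in\widetilde G$ such that $\hat a\cdot s$ lies in the interval $[s,\zeta s)$. These lifts satisfy
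$$\hat a\,\hat b=z^{\,c(a,b)}\,\widehat{ab},$$
where $c:G\times G\to\{0,1\}$ is the standard Euler cocycle of the action on $\overline C$, based at the image $\bar s$ of $s$; see~\cite{Gh}. Thus the reduction of $[c]$ modulo $m$ is the class of $\widetilde G$.

Finally, $G$ is left-orderable, since it is an extension of $\Z$ by an orientable surface group. Choose a left order on the stabilizer of $\bar s$. We order $G$ circularly by first using the orbit map $a\mapsto a\cdot\bar s$, and then using the left order within each coset. This is a left-invariant circular order on a countable group, so it comes from a faithful action on $S^1$; see~\cite[Chapter 2]{C}. The orbit map is monotone of degree one, so this action has Euler class $[c]$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of (a)]
Let $e=e_\Gamma$. Let $\mathcal E\subset H^2(Y;\Z)$ consist of the Euler classes of all actions of $G$ on the circle, together with $e$ and the classes $e_{\Gamma'}$ for which $\Gamma'$ has degree $d$ and $\tau(\Gamma')\neq0$. The Milnor--Wood inequality bounds the value of an Euler class on each element of a basis of $H_2(Y;\Z)$, and the torsion subgroup of $H^2(Y;\Z)$ is finite. So $\mathcal E$ is finite. We choose $m$ so that distinct elements of $\mathcal E$ remain distinct modulo $mH^2(Y;\Z)$.

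Proposition~\ref{lef} gives $L(f_m)=N\tau(\Gamma)\ne0$. By Theorem~\ref{fix}, $f_m$ fixes an ultrafilter. By Proposition~\ref{action}, there is a faithful action whose Euler class is congruent to $e$. Both classes lie in $\mathcal E$, so they are equal.
\end{proof}

\begin{proof}[Proof of (b)]
Ozsv\'ath and Szab\'o~\cite{OS1} proved that $\chi(HF^+(Y,\fs))$ equals the Turaev torsion of $\fs$, up to sign, for every non-torsion $\fs$. When $b_1(Y)=1$, the torsion is taken in the chamber determined by $c_1(\fs)$. For $d<g-1$, this is the chamber in which it vanishes in very negative degrees, which is our convention. So $\tau(\Gamma)\neq0$.

The adjunction inequality gives $0\le d\le 2g-2$. If $d<2g-2$, we apply (a). If $d=2g-2$, then $\fs_\Gamma=\bar\fs_0$, since this is the only \spinc structure of that degree with nonzero Floer homology~\cite{OS2}. In this case $e_\Gamma=0$, which is realized.
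\end{proof}

\begin{proof}[Proof of (c)]
We take $\varphi$ to be pseudo-Anosov. Since $d=1<g-1$, the isomorphisms of Kutluhan--Lee--Taubes~\cite{KLT} and Lee--Taubes~\cite{LT} show that the part of the symplectic Floer homology of the monodromy in the class $\Gamma$ is nonzero. By Cotton-Clay's computation~\cite{CC}, this homology is supported in the Nielsen classes of the fixed points of $\varphi$. So $\varphi$ has a fixed point whose suspension has class $\Gamma$. Let $\gamma\in G$ represent this suspension.

Distinct fixed points of a pseudo-Anosov map lie in distinct Nielsen classes. The index of a fixed point with $n\ge2$ prongs is $1$ or $1-n$. Hence the Nielsen class of $\gamma$ has nonzero index.

For $d=1$ we have $\YY=Y$, so $\pi_1(\XX)=G$. The homotopy classes of sections of $\XX$ are the $\pi$-conjugacy classes of elements of degree one in $G$. These are also their $G$-conjugacy classes, since such an element generates $G/\pi$ and commutes with itself.

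Let $e=e_\Gamma$, and choose $m$ as in the proof of (a). By Lemmas~\ref{euler} and \ref{lift}, the section $\gamma$ lifts to $\XX_m$. So the fundamental group of a component of $\XX_m$ is a finite index subgroup $G_m\subset G$ which contains $\gamma$.

The group $G$ is conjugacy separable~\cite{HWZ}. Choose a finite quotient of $G$ in which $\gamma$ is not conjugate to any of the finitely many $\sigma_y$ lying outside its conjugacy class. We may assume that the kernel is contained in $G_m$. Let $\pi'$ be the intersection of this kernel with $\pi$.

The subgroup $\pi'\langle\gamma\rangle\subset G_m$ defines a finite cover $\XX'\to\XX_m$. It fibers over $S^1$; we call its fiber $X'$ and its monodromy $f'$. A section of $\XX$ lifts to $\XX'$ exactly when it is conjugate to an element of $\pi'\gamma$. So the sections $\sigma_y$ which lift are those conjugate to $\gamma$, and they all have the same number of lifts. As in Proposition~\ref{lef}, $L(f')$ is a positive multiple of the index of the Nielsen class of $\gamma$. Thus $L(f')\ne0$.

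By lifting a triangulation of $X_m$, we give $X'$ a semi-algebraic structure for which the covering map is semi-algebraic. The lift $f'$ of $f_m$ is then semi-algebraic too. By Theorem~\ref{fix}, it fixes an ultrafilter, whose image is an ultrafilter on $X_m$ fixed by $f_m$. We conclude as in (a).
\end{proof}

\section{Euler numbers}\label{SecCor}

\begin{proof}[Proof of Corollary~\ref{half}]
Taking $\chi$ trivial in (\ref{zeta}), we see that $c_d$ is the sum of $\tau(\Gamma)$ over the classes of degree $d$. So if $c_d\ne0$, Theorem~\ref{main}(a) gives a faithful action with Euler number $d+2-2g$. Reversing the orientation of the circle proves the first assertion.

For the second, write $\Delta(u)=\det(1-u\varphi_*)=\sum_ia_iu^i$. Since $\varphi_*$ is symplectic, $a_i=a_{2g-i}$. We have $c_d=\sum_{i\le d}(d+1-i)a_i$, and the symmetry gives
$$c_d-c_{2g-2-d}=\sum_{i=0}^{2g}(d+1-i)a_i=(d+1-g)\,\Delta(1).$$
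If $b_1(Y)=1$, then $\Delta(1)\ne0$. So for $0<k<2g-2$ and $k\ne g-1$, one of $c_k$ and $c_{2g-2-k}$ is nonzero, and the first assertion applies. The Euler numbers $0$ and $2g-2$ are always realized. Finally, $c_1(\fs_0)$ is divisible by $2$, so Nielsen's action lifts to the double cover of the circle. The lift is faithful and has Euler number $\pm(g-1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{all}]
By the Milnor--Wood inequality and Corollary~\ref{half}, it suffices to show that $c_d\neq0$ for $0\le d<2g-2$.

An L-space knot is fibered~\cite{Ni}, and the nonzero coefficients of its Alexander polynomial are $\pm1$ and alternate in sign~\cite{OS3}. So $\Delta(u)/(1-u)$ has constant term $1$, and all its coefficients are $0$ or $1$. Therefore $c_d\ge1$ for all $d\geq0$. This proves (a).

Each $c_d$ is a polynomial function of $\varphi_*\in\mathrm{Sp}(2g,\Z)$. Its value at the identity is the coefficient of $u^d$ in $(1-u)^{2g-2}$, which is nonzero. The mapping class group surjects onto $\mathrm{Sp}(2g,\Z)$, and a simple random walk on this group leaves any proper algebraic subvariety with probability tending to $1$; see~\cite{R}. This proves (b).
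\end{proof}

We end with the example mentioned in the introduction.

\begin{prop}\label{example}
Suppose that $g\ge3$ and that $\varphi$ generates a free action of $\Z/n$ on $\Sigma$, where $n\ge2$. Then no action of $G$ on the circle has Euler number $2g-3$.
\end{prop}

\begin{proof}
The group $G$ is a central extension of $\pi_1(\Sigma/\varphi)$ by an infinite cyclic group $\langle h\rangle$, and $\pi$ maps isomorphically onto a subgroup of index $n$ in the quotient. Consider an action with Euler number $k=2g-3$. Since $k\neq0$, it has no invariant measure. After a semi-conjugacy, which does not change $k$, we may assume that it is minimal. Its centralizer is then a finite cyclic group acting freely~\cite{Gh}, of some order $q$.

The induced action on the quotient circle has Euler number $qk$. Since $k>g-1$, the Milnor--Wood inequality forces $q=1$. So $h$ acts trivially, and the action factors through $\pi_1(\Sigma/\varphi)$. It follows that $n$ divides $k$. This is impossible, because $n$ divides $2g-2$.
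\end{proof}

\end{document}
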